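\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\sS}{\mathscr S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\rd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Ent}{Ent}
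\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Var}{Var}

\title{Osterwalder--Schrader axioms and Goldstone bosons\\ for multicomponent $\Phi^4_3$ models at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Summary}
We construct the three-dimensional Euclidean quantum field theory of an $N$-component field with any stable polynomial interaction of degree four. The interaction need not be small or symmetric. We reach infinite volume along spheres of growing radius, a device used for the $P(\Phi)_2$ model in \cite{DDJ,Jah}. Almost every pure phase of every limit measure is non-Gaussian and satisfies all the Osterwalder--Schrader axioms, including rotation invariance and clustering.

We then show that a large negative mass term produces phases in which the field has non-zero mean, and that the broken continuous symmetries give rise to massless particles. In particular, for every $N\ge2$ the $O(N)$ model yields a Wightman theory with at least $N-1$ Goldstone bosons.

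\section{Introduction and the main result}\label{sec:intro}
A relativistic quantum field theory can be specified by a probability measure on distributions over Euclidean space. Osterwalder and Schrader \cite{OS75} found conditions on the measure from which a Wightman theory with a unique vacuum can be reconstructed. We use them in the following form.

\begin{dfn}
Let $\mu$ be a probability measure on $\sS'=\sS'(\bR^3;\bR^N)$, and write $\mu(F)=\int F\,\rd\mu$.
\begin{itemize}
\item[OS0] (Regularity). There are a Schwartz norm $\|\cdot\|_{\mathrm s}$ and constants $C,\beta$ such that $\mu(|\phi(f_1)\cdots\phi(f_k)|)\le C^k(k!)^\beta\prod_i\|f_i\|_{\mathrm s}$ for all $k$ and all test functions.
\item[OS1] (Euclidean invariance). $\mu$ is invariant under all isometries of $\bR^3$.
\item[OS2] (Reflection positivity). If $\theta$ is the reflection in a plane and the real function $F\in L^2(\mu)$ depends only on the field on one open side of that plane, then $\mu(F\cdot F\circ\theta)\ge0$.
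\item[OS3] (Symmetry). The moments are symmetric. This is automatic for a measure.
\item[OS4] (Clustering). For $F,F'\in L^2(\mu)$, the covariance of $F$ and the translate of $F'$ by $x$ tends to zero as $|x|\to\infty$.
\end{itemize}
\end{dfn}

The difficulty is to obtain OS1 and OS2 together. Lattices and boxes break rotation invariance, and isotropic momentum cutoffs in general break reflection positivity. The usual remedy is to show that the infinite volume limit does not depend on the approximation. That step uses weak coupling or special inequalities, and neither is available for a general interaction of several fields. Duch, Dybalski and Jahandideh \cite{DDJ,Jah} avoid it in two dimensions. A large sphere is reflection positive, and its isometry group contracts to the Euclidean group, so every limit of measures on spheres has both properties. We use this idea to solve the three-dimensional problem.

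\subsection*{Review of the literature}
\begin{itemize}
\item[$\blacksquare$] Glimm and Jaffe \cite{GJ73} proved ultraviolet stability of $\Phi^4_3$. Feldman and Osterwalder \cite{FO76} and Magnen and S\'en\'eor \cite{MS76} verified the axioms at weak coupling. Extensions to strong coupling \cite{SS76,Par77} use inequalities special to the scalar interaction.
\item[$\blacksquare$] Fr\"ohlich, Simon and Spencer \cite{FSS76} derived symmetry breaking in the $O(N)$ model from the K\"all\'en--Lehmann representation. The Lee--Yang theorem that they invoke covers $N\le3$. The review \cite{Fr24} describes their argument and the derivation of Goldstone bosons from a conserved current.
\item[$\blacksquare$] Gubinelli and Hofmanov\'a \cite{GH21} constructed the $O(N)$ model at any coupling and verified the axioms other than rotation invariance and clustering. They name rotation invariance as a main open problem.
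\item[$\blacksquare$] Albeverio and Kusuoka \cite{AK21} constructed a rotation invariant scalar measure. The obstruction to reflection positivity for cutoffs of this kind is discussed in \cite{BDFLL}.
\item[$\blacksquare$] Duch, Hairer, Yi and Zhao \cite{DHYZ} obtained all the axioms by stochastic quantization at small coupling. They note that their method extends to the $O(N)$ model in that regime.
\item[$\blacksquare$] Barashkov and Gubinelli \cite{BG20} constructed the scalar measure on a torus by a variational method, which was developed further in \cite{CGW22,BGu25}. Bailleul, Dang, Ferdinand and T\^o \cite{BDFT} constructed it on closed manifolds as the invariant measure of a stochastic PDE.
\end{itemize}

\subsection*{Multicomponent $\Phi^4_3$ models and the main result}
Fix $N\ge1$ and a real polynomial $P$ of degree four on $\bR^N$ whose quartic part $P_4$ is strictly positive on $\bR^N\setminus\{0\}$. Let $M=\bS_R\subset\bR^4$ be the three-sphere of radius $R\ge100$, with distance $d$ and volume $|M|$. Let $\nu_R$ be the centered Gaussian measure on $\mathscr D'(M;\bR^N)$ whose components are independent with covariance $G=(1-\Delta)^{-1}$.

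Fix a smooth function $h\ge0$, supported in $(-1,1)$ and equal to $1$ near $0$. For $\eps\in(0,1]$ let $k_\eps$ be the operator whose kernel is proportional to $h(d(x,x')/\eps)$, normalized by $k_\eps1=1$. For $K=k_\eps$ put
\[
\Gamma=KGK^*,\qquad \gamma(x)=\int_M\Gamma(x,x')^3\,\rd x',
\]
\begin{equation}\label{eq:model}
V^K(\phi)=\int_M\Big(\wick{P(K\phi)}+\frac{\gamma}{12}\,\wick{|D^3P(K\phi)|^2}\Big)\rd x,\qquad
\mu^K=\frac{e^{-V^K}}{\mathcal Z^K}\,\nu_R .
\end{equation}
The Wick ordering refers to the variance $\Gamma(x,x)$, and $|D^3P|^2=\sum_{a,b,c}(\partial_a\partial_b\partial_cP)^2$. The second term of $V^K$ is the usual logarithmic mass counterterm. For $P=\lambda v^4$ and $N=1$ it equals $48\lambda^2\gamma\,\wick{(K\phi)^2}$.

We compare $M$ with $\bR^3$ by the stereographic map
\[
\jmath_R(x)=\frac{R\,(4Rx,\ |x|^2-4R^2)}{|x|^2+4R^2},
\]
and set $f^R=f\circ\jmath_R^{-1}$ for $f\in C_c^\infty(\bR^3;\bR^N)$. Convergence of measures will mean convergence of the joint laws of finitely many variables $\phi(f)$. When $R\to\infty$, the variables on the sphere are $\phi(f^R)$. The \emph{pure phases} of a translation invariant measure $\mu$ are its ergodic components $\mu_\omega$, that is, its conditional laws given the translation invariant events. We index them by $\omega\in\sS'$, distributed according to $\mu$. Finally, $\|f\|_*=\sum_{z\in\mathbb Z^3}\|f\|_{L^{4/3}(B(z,1))}$.

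\begin{thm}\label{thm:main}
\begin{itemize}
\item[(A)] For every $R$, the measures $\mu^{k_\eps}$ converge as $\eps\to0$ to a measure $\mu_R$.
\item[(B)] Every sequence $R\to\infty$ has a subsequence along which $\mu_R$ converges to a measure $\mu$ on $\sS'$. Every such $\mu$ satisfies OS1 and OS2, and
\begin{equation}\label{eq:moments}
\|\phi(f)\|_{L^p(\mu)}\le Cp^{1/4}\|f\|_*\qquad(p\ge1).
\end{equation}
\item[(C)] Almost every pure phase $\mu_\omega$ of $\mu$ is non-Gaussian and satisfies OS0--OS4. Its mean is a constant $\varphi_\omega\in\bR^N$ and its covariance is
\begin{equation}\label{eq:KL}
\int_{[0,\infty)}(m^2-\Delta)^{-1}\rho_\omega(\rd m),
\end{equation}
where $\rho_\omega$ is a measure with values in positive semidefinite $N\times N$ matrices, whose total mass is the identity matrix.
\end{itemize}
\end{thm}

The rank of $\rho_\omega(\{0\})$ is the number of massless scalar particles that the field creates from the vacuum in the reconstructed theory.

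\begin{thm}\label{thm:goldstone}
\begin{itemize}
\item[(A)] Replace $P(v)$ by $P(v)-\sigma|v|^2$. Then $\int|\varphi_\omega|^2\mu(\rd\omega)\to\infty$ as $\sigma\to\infty$, uniformly over the limit measures $\mu$.
\item[(B)] Let $Q$ be a real antisymmetric matrix with $P\circ e^{sQ}=P$ for all $s\in\bR$. For every limit measure $\mu$ and almost every $\omega$, the vector $Q\varphi_\omega$ lies in the range of $\rho_\omega(\{0\})$.
\end{itemize}
\end{thm}

Applying (B) to a basis of the Lie algebra of $O(N)$ gives the following.

\begin{cor}
Let $N\ge2$, $\lambda>0$ and $P=\lambda|v|^4-\sigma|v|^2$ with $\sigma\ge\sigma_0(N,\lambda)$. Then the model has a non-Gaussian pure phase which satisfies OS0--OS4, breaks the $O(N)$ symmetry, and has at least $N-1$ massless particles.
\end{cor}

\begin{rem}
To our knowledge, Theorem~\ref{thm:main}(B),(C) and Theorem~\ref{thm:goldstone} are new for general $P$ outside weak coupling, and in particular for the $O(N)$ model with $N\ge4$. We do not prove that the limit $R\to\infty$ is unique or that it agrees with limits of tori or lattices, and we make no claim about a mass gap.
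\end{rem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:goldstone}]
Theorem~\ref{thm:main}(A) is Proposition~\ref{prop:uv}. Part (B) consists of Propositions~\ref{prop:tight} and~\ref{prop:euclid}, and part (C) of Propositions~\ref{prop:phases} and~\ref{prop:KL}. The two parts of Theorem~\ref{thm:goldstone} are Propositions~\ref{prop:ssb} and~\ref{prop:goldstone}.
\end{proof}

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects kernel bounds and the variational formula. Section~\ref{sec:finite} constructs $\mu_R$. It follows the strategy of \cite{BG20}, which rests on the paracontrolled ansatz of \cite{GIP}, but it replaces Littlewood--Paley blocks by martingale differences in the scale parameter. This makes the resonant terms explicit and allows us to compare mollifiers that have no symmetry. The use of two short-range mollifiers, one invariant and one reflection positive, comes from \cite{DDJ,Jah}.

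Section~\ref{sec:infinite} derives local bounds from a spherical version of the multiple reflection method \cite{GJ87,FILS}. Section~\ref{sec:OS} verifies the axioms; the passage to pure phases is a version of a classical argument \cite[Sec.~19.7]{GJ87}. In Section~\ref{sec:ssb}, the proof of symmetry breaking follows \cite{FSS76}. The massless particles are obtained from an inequality of Mermin--Wagner type \cite{MW66}, so no current has to be constructed. Two longer proofs are placed in the appendices.

\section{Preliminaries}\label{sec:prelim}
Constants in $\lesssim$, and constants called $C$ or $c$, may depend on $N$, $P$, $h$ and on the Lebesgue exponents involved. Unless a subscript indicates it, they do not depend on $R$, $\eps$, the mollifier, the scale index or the control.

\subsection{3-dimensional sphere}
Let $\cK_\eps$ be the class of operators with kernels $K(x,x')=k_\eps(\pi(x),x')$, where $\pi:M\to M$ is Borel and $d(\pi(x),x)\le2\eps$. Then $K1=1$ and $0\le K(x,x')\le\bar k:=C\eps^{-3}1_{\{d\le3\eps\}}$, where $d=d(x,x')$. In particular $K$ and $K^*$ are bounded on every $L^p$. We define $\Gamma$, $\gamma$, $V^K$ and $\mu^K$ for every $K\in\cK_\eps$ by the formulas above. The potential $V^K$ is bounded below.

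For $t\ge0$ let
\[
g_t=(4^t-\Delta)^{-1},\qquad J_t=\sqrt{\log4}\;2^tg_t,\qquad\text{so that}\quad\int_t^\infty J_r^2\,\rd r=g_t,\quad g_0=G .
\]
By the Li--Yau bound \cite{LY86}, the heat kernel of $M$ at time $s$ is at most $C(1+s^{-3/2})e^{-d^2/5s}$. Integration in $s$ gives
\begin{equation}\label{eq:kernels}
0\le g_t(x,x')\lesssim d^{-1}e^{-2^td/3},\qquad 0\le (J_t^2)(x,x')\lesssim2^te^{-2^td/3}.
\end{equation}
Put $\dot\Gamma_t=KJ_t^2K^*$ and $\Gamma_{s,t}=\int_s^t\dot\Gamma_r\,\rd r$. Then $\Gamma=\Gamma_{0,\infty}$ and $0\le\Gamma_{0,t}(x,x')\lesssim2^t$. The kernel of $\Gamma_{t,\infty}$ is bounded by the kernel $c_t$ of $\bar kg_t\bar k$, which depends only on $d$ and satisfies
\begin{equation}\label{eq:majorant}
c_t\lesssim\frac1{d+\eps},\qquad\int_Mc_t\,e^{d/10}\,\rd x'\lesssim4^{-t},\qquad\int_Mc_t^2\,e^{d/10}\,\rd x'\lesssim2^{-t}.
\end{equation}
The first two bounds follow from \eqref{eq:kernels}. The third follows from them by splitting the integral at $d=2^{-t}$.

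For integers $i\ge0$ let $\Gamma_i^{(m)}$ be the operator with kernel $\Gamma_{i,\infty}(x,x')^m$, and let $\Lambda_i=\gamma-\Gamma_i^{(3)}$.

\begin{lem}\label{lem:kernel}
For $K\in\cK_\eps$ it holds that
\begin{itemize}
\item[(A)] $\|\Gamma_i^{(2)}f\|_{L^p}\lesssim2^{-i}\|f\|_{L^p}$,
\item[(B)] $\|Kf-f\|_{L^2}\lesssim\eps\|\nabla f\|_{L^2}$,
\item[(C)] $\|\Lambda_iKf\|_{L^2}\lesssim(1+i)\|f\|_{L^2}+2^{-i}\|\nabla f\|_{L^2}$.
\end{itemize}
\end{lem}
\begin{proof}
Item (A) is Schur's test and \eqref{eq:majorant}. The sphere is a Lie group with a bi-invariant metric. Right multiplication by $a$ moves every point by the same distance $|a|$, and $\|f(\cdot\,a)-f\|_{L^2}\le|a|\,\|\nabla f\|_{L^2}$. This and $K\le\bar k$ give (B). For (C), write $F=Kf$ and
\begin{equation}\label{eq:Lambda}
\Lambda_iF(x)=F(x)\int(\Gamma^3-\Gamma_{i,\infty}^3)(x,x')\,\rd x'+\int\Gamma_{i,\infty}(x,x')^3\,\big(F(x)-F(x')\big)\,\rd x' .
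\end{equation}
The first integrand lies between $0$ and $3\Gamma_{0,i}\Gamma^2\lesssim\min(2^i,d^{-1})c_0^2$, whose integral is $O(1+i)$. By (B), $\|F(\cdot\,a)-F\|_{L^2}\lesssim(|a|+\eps)\|\nabla f\|_{L^2}$. So the second term has norm at most $C\|\nabla f\|_{L^2}\int c_i^3(d+\eps)\,\rd x'\lesssim2^{-i}\|\nabla f\|_{L^2}$.
\end{proof}

\subsection{Variational formula}
For random fields on $M$ we use the norms and the pairing per unit volume,
\[
\|f\|_p^p=\frac1{|M|}\bE\int_M|f|^p\,\rd x,\qquad\la f,f'\ra=\frac1{|M|}\bE\int_Mf\cdot f'\,\rd x .
\]
A \emph{control} consists of a filtered probability space $(\Omega,\cF_\infty,(\cF_t)_{t\ge0},\mathbb P)$, a cylindrical Wiener process $B$ on $L^2(M;\bR^N)$, and a progressively measurable process $u$ with $\|u\|^2:=\int_0^\infty\|u_t\|_2^2\,\rd t<\infty$. We set
\[
X=\int_0^\infty J_t\,\rd B_t,\qquad Z=\cJ u:=\int_0^\infty J_tu_t\,\rd t .
\]
The law of $X$ is $\nu_R$. A bar denotes mollification, as in $\bar X=KX$ and $\bar Z=KZ$.

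We use the following result of F\"ollmer \cite{Fo85,Leh13}, which underlies the Bou\'e--Dupuis formula \cite{BD98}. For every control, the relative entropy satisfies $\Ent(\Law(X+Z)|\nu_R)\le\frac12|M|\|u\|^2$. Every probability measure equivalent to $\nu_R$ and of finite relative entropy is the law of $X+Z$ for some control that gives equality. (To find that control, weight Wiener measure by the density, write the density martingale as a stochastic exponential, and let $u$ be its integrand. Only Girsanov's theorem and martingale representation are used, so the proof applies to cylindrical processes.)

Define
\[
\cE(u)=\frac{\bE V^K(X+Z)}{|M|}+\frac12\|u\|^2,\qquad\cE_*=-\frac{\log\mathcal Z^K}{|M|}.
\]
The cost $\cE(u)$ is finite exactly when $\|\bar Z\|_4<\infty$, and we then call the control \emph{admissible}. Since $\Ent(\mu'|\mu^K)=\Ent(\mu'|\nu_R)+\mu'(V^K)+\log\mathcal Z^K$, we obtain
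\begin{equation}\label{eq:entropy}
\Ent(\Law(X+Z)|\mu^K)\le|M|\,(\cE(u)-\cE_*).
\end{equation}
For every test function $f$ there is an admissible control with $\Law(X+Z)\propto e^{\phi(f)}\mu^K$ and with equality in \eqref{eq:entropy}. For that control,
\begin{equation}\label{eq:laplace}
\log\mu^K(e^{\phi(f)})=\bE Z(f)-|M|\,(\cE(u)-\cE_*).
\end{equation}
For $f=0$ we call it the \emph{optimal control}. It has cost $\cE_*$, which is the minimum over all controls.

\subsection{Martingale blocks}
Let $\bE_t=\bE[\,\cdot\,|\cF_t]$ for $t\ge0$, and $\bE_{-1}=0$. For a random field $f$ and an integer $j\ge0$ we write
\[
f_j=\bE_jf,\qquad\delta_jf=f_j-f_{j-1},\qquad f_{\ge j}=f-f_{j-1},\qquad[f]_j=\|\delta_jf\|_2+2^{-j}\|\nabla\delta_jf\|_2 .
\]
The adjoint of $\cJ$ is $(\cJ^*f)_t=J_t\bE_tf$. The operator $\cI=\cJ\cJ^*=\int_0^\infty J_t^2\,\bE_t\,\rd t$ is self-adjoint and commutes with $\delta_j$. Only times $t>j-1$ contribute to $\cI\delta_j$ and to $\delta_j\cJ$. Hence \eqref{eq:kernels} and the spectral theorem give
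\begin{equation}\label{eq:schauder}
\|\cI\delta_jf\|_p\le C4^{-j}\|\delta_jf\|_p,\qquad[\cI f]_j\lesssim4^{-j}\|\delta_jf\|_2,\qquad[\cJ u]_j\lesssim2^{-j}\|u\|,
\end{equation}
with $C$ independent of $p$.

For $0\le k\le4$ let $A^k=\wick{D^kP(\bar X)}$, a field of symmetric $k$-tensors. Juxtaposition with a vector denotes contraction of one index. The martingale $A_t^k=\bE_tA^k$ is the Wick ordered polynomial $D^kP$ of the Gaussian field $\bar X_t=\bE_t\bar X$, whose variance is $\Gamma_{0,t}(x,x)\lesssim2^t$. Therefore
\begin{equation}\label{eq:A}
\|A_t^k\|_p\le C(p\,2^t)^{(4-k)/2}\qquad(p\ge2),
\end{equation}
with $C$ independent of $p$. The tensor $A^4$ is constant. For fixed $K$ we also have $\Gamma_{j,\infty}(x,x)\le C_\eps4^{-j}$, and so $\|\delta_jA^k\|_p\le C_{\eps,p}2^{-j}$. This makes the series below absolutely convergent.

\section{Finite volume measure}\label{sec:finite}
\subsection{Renormalized cost}
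Define the paraproduct $\Pi f=\sum_{j\ge1}\delta_jA^2\,f_{j-1}$, whose $j$-th term is its $j$-th block. Put
\[
Y=\cI K^*A^1,\qquad\cT=\cI K^*\Pi K .
\]
For an admissible control we set
\begin{equation}\label{eq:ell}
\ell=u+\cJ^*K^*(A^1+\Pi\bar Z),\qquad H=Z+Y=\cJ\ell-\cT Z,\qquad n=1+\|\ell\|+\|\bar Z\|_4^2 .
\end{equation}
By \eqref{eq:schauder}, \eqref{eq:A} and H\"older's inequality,
\begin{gather}
\|\delta_j\cT f\|_p\le Cq\,2^{-j}\|\bar f_{j-1}\|_{p'}\qquad(1/p=1/p'+1/q,\ q\ge2),\label{eq:T}\\
\|\delta_jY\|_p+[Y]_j\lesssim2^{-j/2},\qquad[H]_j\lesssim2^{-j}(\|\ell\|+\|\bar Z\|_4).\label{eq:YH}
\end{gather}
The constant in \eqref{eq:T} does not depend on the exponents.

\begin{lem}\label{lem:resolvent}
Let $q>4$. If $\|f\|_q<\infty$, then $(1+\cT)Z=f$ has a unique solution with $\|Z\|_4<\infty$, and $\|Z\|_4\lesssim\|f\|_q$. Consequently, every progressively measurable $\ell$ with $\|\ell\|+\|\cJ\ell\|_q<\infty$ arises through \eqref{eq:ell} from exactly one admissible control.
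\end{lem}
\begin{proof}
Write $Z=f-w$. The equation $\delta_jw=\delta_j\cT(f-w)$ determines $\delta_jw$ from $w_{j-1}$, starting with $w_0=0$. Choose $q_j=cj^2$ with $\sum_{j\ge1}1/q_j=1/4-1/q$. Let $p_0=q$ and $1/p_j=1/p_{j-1}+1/q_j$. By \eqref{eq:T},
\[
\|\delta_jw\|_{p_j}\lesssim j^22^{-j}\big(\|f\|_q+\|w_{j-1}\|_{p_{j-1}}\big).
\]
The discrete Gronwall lemma gives $\sum_j\|\delta_jw\|_4\lesssim\|f\|_q$. For the last claim, take $f=\cJ\ell-Y$ and $u=\ell-\cJ^*K^*(A^1+\Pi\bar Z)$. Then $\cJ u=Z$.
\end{proof}

With $S_i=\bar Z_i+\bar Z_{i-1}$, define for $i\ge0$
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi_i={}&\tfrac12\la\delta_iA^2,\bar H_{\ge i}(\bar H_{\ge i}-2\bar Y_{\ge i})\ra
+\tfrac16\la\delta_iA^3,\,3\bar Z_{i-1}^2\,\delta_i\bar H+(3\bar Z_{i-1}+\bar Z_{\ge i})\bar Z_{\ge i}^2\ra\\
&-\tfrac12\la A_i^3\,\delta_i\bar H,\Gamma_i^{(2)}A_i^2\ra
-\tfrac14\la A_i^3\,\delta_i\bar Z,\Gamma_i^{(2)}(A_i^3S_i)\ra
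-\tfrac14\la A^4S_i\,\delta_i\bar Z,\Gamma_i^{(2)}A_i^2\ra\\
&+\tfrac16\la A_i^3,\Lambda_iA^4\delta_i\bar H\ra
+\tfrac1{12}\la A^4\delta_i\bar Z,\Lambda_iA^4\delta_i\bar Z\ra .
\end{aligned}
\end{equation}
Products of vectors are tensor products.

\begin{prop}\label{prop:cost}
There is a number $\fc$, depending only on $P$, $R$ and $K$, such that for every admissible control
\begin{equation}\label{eq:cost}
\cE(u)=\fc+\tfrac12\|\ell\|^2+\la P_4(\bar Z),1\ra+\sum_{i\ge0}\Psi_i,\qquad|\Psi_i|\lesssim2^{-i/6}n^{11/6}.
\end{equation}
\end{prop}
\begin{proof}
See Appendix~\ref{app:cost}.
\end{proof}

\begin{cor}\label{cor:stability}
Every admissible control satisfies $cn^2-C\le\cE(u)-\fc\le Cn^2$. Moreover $|\cE_*-\fc|\lesssim1$, the optimal control has $n\lesssim1$, and for every test function $f$
\begin{align}
\log\mu^K(e^{\phi(f)})&\le C|M|+C(f,Gf)_{L^2},\label{eq:exp2}\\
\log\mu^K(e^{\phi(K^*f)})&\le C|M|+C\int_M|f|^{4/3}\,\rd x.\label{eq:exp4}
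\end{align}
\end{cor}
\begin{proof}
The first claim follows from \eqref{eq:cost} and $P_4(v)\ge c|v|^4$. By Lemma~\ref{lem:resolvent}, the control with $\ell=0$ has $n\lesssim1$. This gives the next two claims. By \eqref{eq:YH} with $j=0$, $|\bE Z(f)|\lesssim|M|^{1/2}n\,(f,Gf)^{1/2}$. By H\"older's inequality, $|\bE Z(K^*f)|\le|M|^{1/4}n^{1/2}\|f\|_{L^{4/3}}$. Insert these bounds in \eqref{eq:laplace}, use $\cE(u)-\cE_*\ge cn^2-C$, and apply Young's inequality.
\end{proof}

By homogeneity, \eqref{eq:exp2} implies
\begin{equation}\label{eq:fixedR}
\|\phi(f)\|_{L^p(\mu^K)}\le C_{p,R}\,(f,Gf)^{1/2},\qquad\text{hence}\qquad\|k_r\phi(x)\|_{L^p(\mu^K)}\le C_{p,R}\,r^{-1/2}.
\end{equation}
To compare two controls we need slightly more integrability than the cost provides.

\begin{lem}\label{lem:higher}
Let $u$ be optimal and $\mathfrak m=\sup_{l\in\mathbb N_0}2^{-3l/4}\|k_{2^{-l}}(X+Z)\|_{162}$. Then
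\[
\|Z\|_{9/2}+\|\cJ\ell\|_{13/3}\lesssim1+\mathfrak m,\qquad\mathfrak m\le C_R .
\]
\end{lem}
\begin{proof}
The bound on $\mathfrak m$ is \eqref{eq:fixedR}. Put $H^l=k_{2^{-l}}H$. Lemma~\ref{lem:kernel}(B) and \eqref{eq:YH} give
\[
\|H^l-H\|_2\lesssim\sum_j\min(2^{-l},2^{-j})\lesssim(1+l)2^{-l}.
\]
From $H=(X+Z)-X+Y$ we get $\|H^l\|_{162}\lesssim(1+\mathfrak m)2^{3l/4}$. Since $\frac29=\frac7{16}\cdot\frac12+\frac9{16}\cdot\frac1{162}$, interpolation yields $\|H^{l+1}-H^l\|_{9/2}\lesssim(1+\mathfrak m)(1+l)2^{-l/64}$. Summing over $l$ bounds $H$, and hence $Z$. Finally $\cJ\ell=H+\cT Z$, and \eqref{eq:T} applies.
\end{proof}

\subsection{Existence of the UV limit}
\begin{prop}\label{prop:uv}
For every $R$ there is a measure $\mu_R$ such that $\mu^K\to\mu_R$, together with all moments, as $\eps\to0$ with any choice of $K\in\cK_\eps$.
\end{prop}
\begin{proof}
Fix $R$ and take $K\in\cK_\eps$, $K'\in\cK_{\eps'}$. In this proof constants may depend on $R$, and $o(1)$ refers to $\eps,\eps'\to0$. Let $u$ be optimal for $K$. Primes denote the objects built from $K'$ and the same process $B$. By Lemmas~\ref{lem:higher} and~\ref{lem:resolvent} there is a control $u'$, admissible for $K'$, with $\ell'=\ell$ and $n'\lesssim1$. It satisfies
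\begin{equation}\label{eq:diff}
(1+\cT')(Z'-Z)=Y-Y'+(\cT-\cT')Z .
\end{equation}

The $j$-th block of the right-hand side is $O(2^{-j/2})$ in $\|\cdot\|_{13/3}$. For fixed $j$ it is $o(1)$ in $\|\cdot\|_2$, for three reasons.
\begin{itemize}
\item The covariance of $X_j$ is continuous, so $\|A_j^k-A_j'^k\|_p=o(1)$ for every $p$.
\item By Lemma~\ref{lem:kernel}(B), $\cI(K^*-1)$ has norm $O(\eps)$ with respect to $\|\cdot\|_2$, because its adjoint is $(K-1)\cI$. The same holds for $K'$.
\item By Lemma~\ref{lem:kernel}(B) and \eqref{eq:YH}, $\|(K-K')Z\|_2=o(1)$. Interpolation with Lemma~\ref{lem:higher} gives $\|(K-K')Z\|_4=o(1)$.
\end{itemize}
By interpolation, the right-hand side of \eqref{eq:diff} is $o(1)$ in $\|\cdot\|_{17/4}$. Lemma~\ref{lem:resolvent} gives $\|Z'-Z\|_4=o(1)$, and so $\|K'Z'-KZ\|_4=o(1)$. The same arguments give $\|K'Y'-KY\|_4=o(1)$.

Next, $\Psi_i'-\Psi_i=o(1)$ for fixed $i$. Indeed, for every $r>0$ the kernels $\Gamma_{i,\infty}$ and $\Gamma'_{i,\infty}$ converge to $g_i$ uniformly on $\{d\ge r\}$, and likewise for $i=0$. The region $\{d<r\}$ contributes at most $C_ir$ to the bounds (A) and (C) of Lemma~\ref{lem:kernel}, as one sees from \eqref{eq:majorant} and \eqref{eq:Lambda}. All other factors in \eqref{eq:Psi} converge by the previous paragraph.

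The bound in \eqref{eq:cost} now gives $\cE'(u')-\fc'=\cE_*-\fc+o(1)$. In particular $\cE_*'-\fc'\le\cE_*-\fc+o(1)$. Exchanging $K$ and $K'$ gives the opposite inequality, so $\cE'(u')-\cE_*'=o(1)$. By \eqref{eq:entropy} and Pinsker's inequality, $\Law(X+Z')$ is $o(1)$-close to $\mu^{K'}$ in total variation. Since $\Law(X+Z)=\mu^K$ and $\|Z'-Z\|_2=o(1)$, the characteristic functionals of $\mu^K$ form a Cauchy family. Their limit is continuous by \eqref{eq:fixedR}, and Minlos' theorem gives $\mu_R$. The moments converge by \eqref{eq:fixedR}.
\end{proof}

\subsection{Symmetries of the finite volume measure}
\begin{prop}\label{prop:rp}
The measure $\mu_R$ is invariant under $O(4)$. It is reflection positive for the reflection $\theta$ in every hyperplane through the origin of $\bR^4$.
\end{prop}
\begin{proof}
Invariance follows by taking $K=k_\eps$. For positivity, let $\pi$ move each point at distance less than $2\eps$ from the equator of $\theta$ along the normal geodesic, away from the equator, to distance $2\eps$. Let $\pi$ fix the other points. The equator itself is a null set and plays no role. The resulting $K\in\cK_\eps$ commutes with $\theta$, and $K(x,\cdot)$ is supported in the open hemisphere containing $x$. Thus $V^K=V_++V_+\circ\theta$, where $V_+$ is bounded below and depends only on the field in one open hemisphere.

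The free field $\nu_R$ is reflection positive \cite[Thm.~2]{Dim04}. Applying this to $Fe^{-V_+}$ shows that $\mu^K$ is reflection positive. By Proposition~\ref{prop:uv}, the inequality passes to $\mu_R$ for bounded continuous cylindrical $F$. It extends to $F\in L^2(\mu_R)$ by density.
\end{proof}

\section{Infinite volume measure}\label{sec:infinite}
\subsection{A priori bound}
Letting $\eps\to0$ in \eqref{eq:exp4} gives
\begin{equation}\label{eq:extensive}
W(f):=\log\mu_R(e^{\phi(f)})\le CR^3+C\int_M|f|^{4/3}\,\rd x .
\end{equation}
We remove the factor $R^3$ by reflections. The sphere has no fine tiling generated by reflections, but it suffices to cover a fixed fraction of it.

\begin{prop}\label{prop:apriori}
If $f$ is supported in a ball of radius $1$ in $M$, then $\|\phi(f)\|_{L^p(\mu_R)}\le Cp^{1/4}\|f\|_{L^{4/3}}$ for all $p\ge1$, with $C$ independent of $p$ and $R$.
\end{prop}
\begin{proof}
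Suppose that $f$ is supported in an open hemisphere bounded by the equator of $\theta$. The Cauchy--Schwarz inequality for the form $(F,F')\mapsto\mu_R(F\cdot F'\circ\theta)$, applied to $e^{\phi(f)}$ and $1$, gives
\begin{equation}\label{eq:double}
W(f)\le\tfrac12W(f+f\circ\theta).
\end{equation}

By invariance we may center the ball at $(0,0,0,R)$. On $\{x_4>0\}$ let $\vartheta_a=\arctan(x_a/x_4)$ for $a=1,2,3$. The set $\{\vartheta_a=\beta\}$ lies in a hyperplane through the origin. The reflection in it sends $\vartheta_a$ to $2\beta-\vartheta_a$. It preserves $x_a^2+x_4^2$ and the other two coordinates. Let $b=3/R$, and let $l$ be the largest integer with $2^{l+1}b\le\pi/6$. Then $2^l\ge cR$.

We treat $a=1,2,3$ in turn. Suppose that the current function is supported in $\{|x_a|\le1,\ x_4\ge R/2\}$, so that $|\vartheta_a|<b$ on its support. Apply \eqref{eq:double} successively with the hyperplanes $\{\vartheta_a=(2^k-1)b\}$, $k=1,\dots,l$. After the $k$-th step the support lies in $\{-b<\vartheta_a<(2^{k+1}-1)b\}$. So each step is allowed, and it adds a copy with disjoint support. At the end $|\vartheta_a|<\pi/6$, so the lower bound on $x_4$ has decreased at most by the factor $\sqrt3/2$. Since $\frac34(R-1)\ge R/2$, the hypothesis holds for all three values of $a$.

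The final function is a sum of $8^l$ isometric copies of $f$ with disjoint supports. By \eqref{eq:extensive},
\[
W(f)\le8^{-l}\Big(CR^3+C8^l\int|f|^{4/3}\Big)\le C+C\int|f|^{4/3}.
\]
Apply this to multiples of $f$. Markov's inequality then gives $\mu_R(|\phi(f)|>t\|f\|_{L^{4/3}})\le Ce^{-ct^4}$, which implies the claim.
\end{proof}

\begin{cor}\label{cor:uniform}
For every $R$ there is $\eps_0(R)>0$ such that, for $K=k_\eps$ with $\eps\le\eps_0(R)$, the optimal control satisfies $\|\cJ\ell\|_{13/3}\lesssim1$.
\end{cor}
\begin{proof}
We bound $\mathfrak m$ in Lemma~\ref{lem:higher}. By \eqref{eq:fixedR}, the terms with $l\ge l_0(R)$ are at most $1$. Each of the finitely many remaining terms converges as $\eps\to0$. Its limit is $O(1)$ by Proposition~\ref{prop:apriori}, because $\|k_r(x,\cdot)\|_{L^{4/3}}\lesssim r^{-3/4}$.
\end{proof}

\subsection{Tightness}
\begin{prop}\label{prop:tight}
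Every sequence $R\to\infty$ has a subsequence along which $\mu_R$ converges, together with all moments, to a measure $\mu$ on $\sS'$. The limit satisfies \eqref{eq:moments}.
\end{prop}
\begin{proof}
The map $\jmath_R$ is $1$-Lipschitz. A partition of unity and Proposition~\ref{prop:apriori} give
\begin{equation}\label{eq:unif}
\|\phi(f^R)\|_{L^p(\mu_R)}\le Cp^{1/4}\|f\|_* .
\end{equation}
So the functionals $f\mapsto\mu_R(e^{i\phi(f^R)})$ are uniformly Lipschitz for the separable norm $\|\cdot\|_*$, and a subsequence converges pointwise. The limit is positive definite and extends continuously to Schwartz space. Minlos' theorem gives $\mu$, and \eqref{eq:unif} gives the remaining claims.
\end{proof}

From now on $\mu$ is any such limit, and $R\to\infty$ refers to the corresponding subsequence.

\section{Integrability and Osterwalder--Schrader axioms}\label{sec:OS}
\subsection{Euclidean invariance and reflection positivity}
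\begin{prop}\label{prop:euclid}
The measure $\mu$ satisfies OS1 and OS2.
\end{prop}
\begin{proof}
Let $\theta$ be the reflection in the plane $\{x\cdot e=a\}$, where $|e|=1$. Let $\theta_R\in O(4)$ be the reflection in the hyperplane orthogonal to $(e,a/R)$. We have $\jmath_R(x)=(x,-R)+O(1/R)$ locally uniformly, and $(x,-R)\cdot(e,a/R)=x\cdot e-a$. Hence $\jmath_R^{-1}\theta_R\jmath_R\to\theta$ locally uniformly. By \eqref{eq:unif}, for $f\in C_c^\infty$,
\[
\|\phi(f^R\circ\theta_R)-\phi((f\circ\theta)^R)\|_{L^2(\mu_R)}\to0 .
\]
If $f$ is supported on one open side of the plane, then for large $R$ the function $f^R$ is supported in the corresponding open hemisphere. So Proposition~\ref{prop:rp} passes to the limit for bounded Lipschitz cylindrical functions. By density, $\mu$ is invariant and reflection positive under $\theta$. Reflections generate the isometry group of $\bR^3$.
\end{proof}

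\subsection{Regularity and clustering}
\begin{prop}\label{prop:phases}
Almost every $\mu_\omega$ satisfies OS0--OS4. Moreover, $\mu_\omega(\exp(\phi(f)^4))<\infty$ for all $f$ in a ball of some Schwartz norm.
\end{prop}
\begin{proof}
\emph{Regularity.} Let $(e_k)_{k\ge0}$ be the Hermite basis of $L^2(\bR^3;\bR^N)$, ordered by degree. The norms $\|e_k\|_*$ grow polynomially. For large $q$, \eqref{eq:moments} shows that $\Xi=\sum_k(1+k)^{-q}|\phi(e_k)|$ satisfies $\|\Xi\|_{L^p(\mu)}\le Cp^{1/4}$. So $e^{c\Xi^4}$ is integrable under $\mu$, and hence under almost every $\mu_\omega$. We have $|\phi(f)|\le\Xi\|f\|_{\mathrm s}$ with $\|f\|_{\mathrm s}=\sup_k(1+k)^q|(f,e_k)|$. This proves OS0 and the last claim.

\emph{Invariance and positivity.} Let $\psi\in L^2(\mu)$ be translation invariant. Approximate it by cylindrical functions with compact support, and translate the approximants. This shows that, up to null sets, $\psi$ depends only on the field in any prescribed half-space. A reflection $\theta$ acts on the space of such $\psi$ as a self-adjoint involution, which is nonnegative by OS2. It is therefore the identity, and every such $\psi$ is invariant under all isometries.

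It follows that for bounded $\psi$ the measure $\psi^2\mu$ satisfies OS1. It satisfies OS2 as well, because $\mu(\psi^2F\cdot F\circ\theta)=\mu(\psi F\cdot(\psi F)\circ\theta)$. Apply these two facts to a countable dense set of isometries, and to trigonometric polynomials with rational coefficients in a countable dense set of test functions. This gives OS1 and OS2 for almost every $\mu_\omega$.

\emph{Clustering.} Let $F\in L^2(\mu_\omega)$ have mean zero, and let $\sigma_F$ be its spectral measure for the translations. By ergodicity $\sigma_F(\{0\})=0$. The measure $\bar\sigma=\int_{SO(3)}\sigma_{F\circ g}\,\rd g$ is rotation invariant and has no atom at $0$. Its Fourier transform $\int\frac{\sin(|p||x|)}{|p||x|}\,\bar\sigma(\rd p)$ tends to zero as $|x|\to\infty$. For each Borel set $E$, the function $g\mapsto\sigma_{F\circ g}(E)$ is continuous, so $\sigma_F\ll\bar\sigma$. Approximating the density by trigonometric polynomials in $L^1(\bar\sigma)$ shows that the Fourier transform of $\sigma_F$ also vanishes at infinity. Polarization gives OS4.
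\end{proof}

\subsection{Two-point function and non-Gaussianity}
On $\bR^3$ we write $k_r$ both for the normalized function proportional to $h(|x|/r)$ and for convolution with it. Let $\kappa=(k_1,(-\Delta)^{-1}k_1)>0$. The Green function of the sphere is
\[
G(x,x')=\frac{\sinh(\beta(\pi R-d))}{4\pi R\sin(d/R)\sinh(\beta\pi R)},\qquad\beta=\sqrt{1-R^{-2}},
\]
and it converges to $e^{-d}/4\pi d$ as $R\to\infty$.

\begin{prop}\label{prop:KL}
Almost every $\mu_\omega$ has the covariance \eqref{eq:KL}, where $\rho_\omega$ has the identity as its total mass. Almost every $\mu_\omega$ is non-Gaussian.
\end{prop}
\begin{proof}
Fix a unit vector $v\in\bR^N$. Let $U_r(\phi)$ be the average of $r\,(v\cdot k_r\phi(x))^2$ over a ball of radius $1$. Take $K=k_\eps$ and the optimal control. By \eqref{eq:majorant}, $\Var U_r(X)\lesssim r^2$. Also $\|k_rX\|_2\lesssim r^{-1/2}$ and $\|k_rZ\|_2\lesssim1$. The law of $U_r$ under $\mu^K$ does not depend on the center of the ball, so we may average over the center. This gives
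\[
\mu^K\big(|U_r-r\,(k_rGk_r)(x,x)|\big)\lesssim r^{1/2}.
\]
For fixed $r$, the bounds \eqref{eq:fixedR} and \eqref{eq:unif} allow us to approximate $U_r$ by Riemann sums. We may therefore let $\eps\to0$ and then $R\to\infty$. We conclude that $U_r\to\kappa$ in $L^1(\mu)$ as $r\to0$. Condition on the invariant events. Along a sequence $r\to0$ we obtain, almost surely,
\begin{equation}\label{eq:canonical}
r\,\Var_{\mu_\omega}\big(v\cdot k_r\phi(0)\big)\to\kappa .
\end{equation}

The K\"all\'en--Lehmann theorem \cite[Sec.~6.2]{GJ87} states that, under OS0--OS4, the truncated two-point function of $v\cdot\phi$ at $x\ne0$ equals $S(|x|)=\int\frac{e^{-m|x|}}{4\pi|x|}\rho^v(\rd m)$ for a unique positive measure $\rho^v$. By the Cauchy--Schwarz inequality, the covariance of $v\cdot k_r\phi$ at two points at distance $4r$ is at most the variance. As $S$ is decreasing, \eqref{eq:canonical} shows that $rS(6r)$ stays bounded. So $\rho^v$ is finite.

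The full truncated two-point function therefore differs from $S$ by a polynomial in $\Delta$ applied to the Dirac mass. If this polynomial were non-zero, it would contribute at least $cr^{-3}$ in absolute value to the variance in \eqref{eq:canonical}, while $S$ contributes $O(r^{-1})$. So it vanishes. The limit in \eqref{eq:canonical} then equals $\kappa\rho^v([0,\infty))$, and $\rho^v$ has mass one. Polarization over a countable dense set of unit vectors $v$ gives $\rho_\omega$.

In particular, $\phi(f)$ has positive variance for every $f\ne0$. A non-degenerate Gaussian variable cannot have the quartic exponential moment of Proposition~\ref{prop:phases}.
\end{proof}

\section{Symmetry breaking and Goldstone bosons}\label{sec:ssb}
Throughout this section $K=k_\eps$.

\subsection{Long range order}
\begin{prop}\label{prop:ssb}
For every $b>0$ there is $\sigma_0$ such that, for $\sigma\ge\sigma_0$, every limit measure for the polynomial $P-\sigma|v|^2$ satisfies $\int|\varphi_\omega|^2\mu(\rd\omega)\ge b-N/4\pi$.
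\end{prop}
\begin{proof}
For an admissible control let
\[
w_r(u)=\|k_r(X+Z)\|_2^2-\|k_rX\|_2^2=2\sum_j\la\delta_jX,k_r^2\delta_jZ\ra+\|k_rZ\|_2^2 .
\]
Here $\|\delta_jX\|_2\lesssim2^{j/2}$ and $Z=H-Y$. Only the first chaos component $Y^{(1)}=\cI K^*D^2P(0)\bar X$ of $Y$ contributes to the sum, and $[Y^{(1)}]_j\lesssim2^{-3j/2}$. By \eqref{eq:YH}, the sum is therefore $O(1+\|\ell\|+\|\bar Z\|_4)$. For the optimal control, Lemma~\ref{lem:kernel}(B) and \eqref{eq:YH} also give
\begin{equation}\label{eq:w}
|w_r-w_{r'}|\lesssim\sum_j2^{j/2}\min(r+r',2^{-j})\lesssim(r+r')^{1/2}.
\end{equation}

Let $\cE_\sigma$ be the cost for $P-\sigma|v|^2$. The counterterm in \eqref{eq:model} does not depend on $\sigma$, so $\cE_\sigma=\cE_0-\sigma w_\eps$. We build a trial control $u^a$ for $\sigma=0$ by Lemma~\ref{lem:resolvent}. Take $\ell$ deterministic, constant on $[0,1]\times M$ and zero for $t>1$, such that $\cJ\ell$ is a constant vector of length $a$. Then $\|\ell\|+\|\bar Z\|_4\lesssim1+a$. Since $\bE\cT Z=0$, we have $\|\bar Z\|_2\ge a-C$. So we can fix $a$ with $w_\eps(u^a)\ge b+1$ for all $\eps$ and $R$.

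Let $u_\sigma$ be optimal for $\cE_\sigma$. By Corollary~\ref{cor:stability} for $\sigma=0$,
\[
\fc-C-\sigma w_\eps(u_\sigma)\le\cE_\sigma(u_\sigma)\le\cE_\sigma(u^a)\le\fc+C_a-\sigma(b+1).
\]
Hence $w_\eps(u_\sigma)\ge b$ for $\sigma\ge\sigma_0:=C+C_a$. Now apply \eqref{eq:w} for the polynomial $P-\sigma|v|^2$, and let $\eps\to0$ and $R\to\infty$. This gives
\[
\mu(|k_r\phi(0)|^2)-N\,(k_r,(1-\Delta)^{-1}k_r)\ge b-C_\sigma r^{1/2}.
\]
By Proposition~\ref{prop:KL}, the two-point function of each component in each phase is at most $1/4\pi|x|$ after truncation. Since $(1-e^{-|x|})/4\pi|x|\le1/4\pi$, the left-hand side is at most $\int|\varphi_\omega|^2\mu(\rd\omega)+N/4\pi$. Let $r\to0$.
\end{proof}

\subsection{Slowly varying rotations}
Let $Q$ be as in Theorem~\ref{thm:goldstone}(B). Constants may now depend on $Q$. The classical argument rotates the field by a slowly varying angle $\alpha(x)$. In the continuum this operation has infinite entropy cost even for the free field. We rotate the driving noise instead, which changes the rotated field only by a small correction.

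\begin{lem}\label{lem:twist}
Let $\eps\le\eps_0(R)$, let $u$ be the optimal control, and let $\phi=X+Z$. Let $\alpha\in C^\infty(M;\bR)$ be non-constant, and put $\fa=\|\nabla\alpha\|_{L^\infty}+\|\Delta\alpha\|_{L^\infty}$. For real $s$ near $0$ there are random distributions $\phi^s=e^{s\alpha Q}(\phi+\zeta^s)$ such that
\[
\Ent(\Law(\phi^s)|\mu^K)\lesssim|M|\,\fa^2s^2,\qquad\|\zeta^s-s\zeta'\|_2=o(s),\qquad\|\zeta'\|_2\lesssim\fa .
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:twist}.
\end{proof}

In what follows, $F$ is a cylindrical function built from compactly supported test functions and a smooth function that is bounded together with its derivatives. We write $DF$ for its $L^2$ gradient, and $\partial_\alpha F(\phi)=\frac{\rd}{\rd s}F(e^{s\alpha Q}\phi)|_{s=0}$.

\begin{prop}\label{prop:bogoliubov}
Fix a non-zero $\alpha\in C_c^\infty(B(0,3))$ and put $\alpha_L=\alpha(\cdot/L)$ for $L\ge1$. If the test functions of $F$ are supported in $B(0,3L)$, then
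\[
|\mu(\partial_{\alpha_L}F)|^2\le C_\alpha L\,\mu\big(F^2+\|DF\|_{L^2}^2\big).
\]
\end{prop}
\begin{proof}
We first work on $M$, with a general $\alpha$ and $F$. For real $\tau$, the entropy inequality gives
\[
\tau s\,\bE F(\phi^s)\le\Ent(\Law(\phi^s)|\mu^K)+\log\mu^K(e^{\tau sF}).
\]
Expand both sides to second order in $s$ using Lemma~\ref{lem:twist}, and optimize over $\tau$. The result is
\[
\Big|\mu^K(\partial_\alpha F)+\bE\int_MDF(\phi)\cdot\zeta'\,\rd x\Big|^2\lesssim|M|\,\fa^2\,\mu^K(F^2).
\]
Estimate the term containing $\zeta'$ by the Cauchy--Schwarz inequality, and let $\eps\to0$. We obtain
\begin{equation}\label{eq:global}
|\mu_R(\partial_\alpha F)|^2\lesssim|M|\,\fa^2\,\mu_R\big(F^2+\|DF\|_{L^2}^2\big).
\end{equation}

Now transport the pair $(\alpha_L,F)$ of the statement to $M$ by $\jmath_R$. For large $R$ we have $\fa\le C_\alpha/L$, and $M$ contains $l\gtrsim|M|/L^3$ disjoint balls of radius $4L$. Place an isometric copy $(\alpha_i,F_i)$ of the pair in each ball. Apply \eqref{eq:global} to $\sum_i\sigma_i\alpha_i$ and $\sum_i\sigma_iF_i$, with signs $\sigma_i=\pm1$. The supports are disjoint, so the left-hand side equals $l^2|\mu_R(\partial_{\alpha_1}F_1)|^2$. The average of the right-hand side over all signs is at most
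\[
C_\alpha|M|L^{-2}\,l\,\mu_R\big(F_1^2+\|DF_1\|_{L^2}^2\big).
\]
Divide by $l^2$ and let $R\to\infty$.
\end{proof}

\subsection{Massless particles}
\begin{prop}\label{prop:goldstone}
For almost every $\omega$, the vector $Q\varphi_\omega$ is orthogonal to the kernel of $\rho_\omega(\{0\})$.
\end{prop}
\begin{proof}
Choose real $\alpha,\chi\in C_c^\infty(\{2<|x|<3\})$ with $\int\chi=0$ and $\int\alpha\chi=1$. Put $\chi_L=L^{-3}\chi(\cdot/L)$ and $\xi_L=\sqrt L\,\phi(\chi_L)\in\bR^N$. Under $\mu_\omega$ the vector $\xi_L$ is centered. By \eqref{eq:KL}, its covariance is
\begin{equation}\label{eq:xi}
\iint\frac{|\hat\chi(p)|^2}{p^2+L^2m^2}\,\frac{\rd p}{(2\pi)^3}\,\rho_\omega(\rd m).
\end{equation}
This matrix is bounded uniformly in $L$ and $\omega$, and it converges to a positive multiple of $\rho_\omega(\{0\})$. In particular $\rho_\omega(\{0\})$ is measurable in $\omega$. The same formula shows that $\phi(\alpha_L\chi_L)\to\varphi_\omega$ in $L^2(\mu)$.

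Let $v(\omega)$ be the orthogonal projection of $Q\varphi_\omega/(1+|Q\varphi_\omega|)$ onto the kernel of $\rho_\omega(\{0\})$. It is translation invariant and $|v|\le1$. Also $v\cdot Q\varphi_\omega\ge0$, with equality only if $v=0$. By \eqref{eq:xi} and dominated convergence, $v\cdot\xi_L\to0$ in $L^2(\mu)$.

Given $\delta>0$, choose an $\bR^N$-valued cylindrical function $b$, of the kind considered above, with $\|b-v\|_{L^2(\mu)}\le\delta$. Let $b_L$ be the average of its translates by the points of $\mathbb Z^3\cap B(0,L)$. Then $\|b_L-v\|_{L^2(\mu)}\le\delta$ and $\|Db_L\|_{L^2}\le C_bL^{-3/2}$. For large $L$ we have $\partial_{\alpha_L}b_L=0$. Define
\[
F_L=b_L\cdot q(\xi_L),\qquad q(\xi)=\frac{\xi}{\sqrt{1+|\xi|^2}} .
\]
Then $\limsup_L\mu(F_L^2)\le2\delta^2$. Since $\sqrt L\,\|\chi_L\|_{L^2}=O(1/L)$, we also have $\mu(\|DF_L\|_{L^2}^2)\to0$. Proposition~\ref{prop:bogoliubov} gives
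\[
\limsup_{L\to\infty}L^{-1/2}|\mu(\partial_{\alpha_L}F_L)|\le C\delta .
\]

On the other hand, $Dq$ is bounded, $v\cdot\xi_L\to0$ and $\phi(\alpha_L\chi_L)\to\varphi_\omega$. Therefore
\[
L^{-1/2}\mu(\partial_{\alpha_L}F_L)=\mu\big(b_L\cdot Dq(\xi_L)\,Q\phi(\alpha_L\chi_L)\big)
=\mu\Big(\frac{v\cdot Q\varphi_\omega}{\sqrt{1+|\xi_L|^2}}\Big)+O(\delta)+o(1).
\]
By Jensen's inequality and \eqref{eq:xi}, $\mu_\omega((1+|\xi_L|^2)^{-1/2})\ge c>0$ uniformly in $L$ and $\omega$. Hence $\mu(v\cdot Q\varphi_\omega)\le C\delta$ for every $\delta>0$, and $v=0$ almost surely.
\end{proof}

\appendix
\section{Stochastic estimates: proof of Proposition~\ref{prop:cost}}\label{app:cost}
We write $\simeq$ for equality up to an expectation that involves $B$ alone. Such expectations do not depend on the control or on its probability space, and their sum is $\fc$. Taylor's formula for Wick polynomials gives
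\begin{equation}\label{eq:taylor}
\begin{aligned}
\cE(u)\simeq{}&\tfrac12\|u\|^2+\la A^1,\bar Z\ra+\tfrac12\la A^2,\bar Z^2\ra+\tfrac16\la A^3,\bar Z^3\ra+\la P_4(\bar Z),1\ra\\
&+\tfrac1{12}\sum_i\la A^4\delta_i\bar Z,\gamma\,(2A_i^3+A^4\delta_i\bar Z)\ra .
\end{aligned}
\end{equation}
In the last line we expanded the counterterm in orthogonal blocks.

\paragraph{Paraproducts.} A block $\delta_jA^k$ is orthogonal to every function of $\bar Z_{j-1}$. Therefore
\begin{align}
\tfrac12\la A^2,\bar Z^2\ra&=\la\Pi\bar Z,\bar Z\ra+\tfrac12\sum_{j\ge0}\la\delta_jA^2,\bar Z_{\ge j}^2\ra,\label{eq:quad}\\
\tfrac16\la A^3,\bar Z^3\ra&=\tfrac16\sum_{j\ge0}\la\delta_jA^3,\,3\bar Z_{j-1}^2\,\delta_j\bar Z+(3\bar Z_{j-1}+\bar Z_{\ge j})\bar Z_{\ge j}^2\ra.\label{eq:cub}
\end{align}
Insert $\bar Z=\bar H-\bar Y$ in the sum in \eqref{eq:quad}, and in the factor $\delta_j\bar Z$ in \eqref{eq:cub}. Up to a constant, this produces the first line of \eqref{eq:Psi} and the term $-\frac12T_3$, where
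\[
T_3=\sum_{j\ge1}\la\delta_jA^3\,\bar Z_{j-1}^2,\bar Y\ra .
\]
Completing the square by means of \eqref{eq:ell} gives
\[
\tfrac12\|u\|^2+\la A^1+\Pi\bar Z,\bar Z\ra\simeq\tfrac12\|\ell\|^2-T_1-\tfrac12T_2,\qquad
T_1=\la\Pi\bar Z,\bar Y\ra,\quad T_2=\la\Pi\bar Z,K\cI K^*\Pi\bar Z\ra .
\]

\paragraph{Resonant terms.} We have $K\cI K^*=\int_0^\infty\dot\Gamma_t\,\bE_t\,\rd t$. So each of $T_1,T_2,T_3$ has the form
\begin{equation}\label{eq:res}
\frac1{|M|}\sum_{j\ge1}\bE\iint\rd x\,\rd x'\;F_{j-1}(x,x')\int_0^\infty\dot\Gamma_t(x,x')\,\delta_jA^k(x)\cdot\bE_t\delta_jA^l(x')\,\rd t .
\end{equation}
Here one index of $A^k$ is contracted with one index of $A^l$, and the remaining indices are contracted with the $\cF_{j-1}$-measurable tensor $F_{j-1}$. For $T_1,T_2,T_3$, respectively,
\[
(k,l)=(2,1),\ (2,2),\ (3,1),\qquad F_j=\bar Z_j(x),\quad\bar Z_j(x)\bar Z_j(x'),\quad\bar Z_j(x)^2 .
\]

Write $F_{j-1}=\sum_{0\le i<j}(F_i-F_{i-1})$ and sum over $j$ first. For $t\le i$ the sum over $j>i$ vanishes. For $t>i$, orthogonality of martingale increments and Wick's theorem give
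\begin{align*}
\sum_{j>i}\bE_i\big[\delta_jA^k(x)\cdot\bE_t\delta_jA^l(x')\big]
&=\bE_i\big[(A_t^k-A_i^k)(x)\cdot(A_t^l-A_i^l)(x')\big]\\
&=\sum_{m\ge1}\frac{\Gamma_{i,t}(x,x')^m}{m!}\,A_i^{k+m}(x)\cdot A_i^{l+m}(x'),
\end{align*}
where $m+1$ pairs of indices are now contracted. Moreover, $\int_i^\infty\dot\Gamma_t\,\Gamma_{i,t}^m\,\rd t=\Gamma_{i,\infty}^{m+1}/(m+1)$ pointwise. Thus \eqref{eq:res} becomes
\begin{align*}
T_1&=\sum_i\Big(\tfrac12\la A_i^3\,\delta_i\bar Z,\Gamma_i^{(2)}A_i^2\ra+\tfrac16\la A^4\delta_i\bar Z,\Gamma_i^{(3)}A_i^3\ra\Big),\\
T_2&=\sum_i\Big(\tfrac12\la A_i^3\,\delta_i\bar Z,\Gamma_i^{(2)}(A_i^3S_i)\ra+\tfrac16\la A^4\delta_i\bar Z,\Gamma_i^{(3)}A^4\delta_i\bar Z\ra\Big),\\
T_3&=\sum_i\tfrac12\la A^4S_i\,\delta_i\bar Z,\Gamma_i^{(2)}A_i^2\ra .
\end{align*}
For $T_2$ we used the symmetry of the kernels and, in its last term, the orthogonality of $\delta_i\bar Z$ and $\bar Z_{i-1}$.

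Now add $-T_1-\frac12T_2-\frac12T_3$ to the last line of \eqref{eq:taylor}. The operators $\gamma$ and $\Gamma_i^{(3)}$ combine to $\Lambda_i$. In the two terms that are linear in $\delta_i\bar Z$, replacing $\delta_i\bar Z$ by $\delta_i\bar H$ changes only the constant. We obtain the last two lines of \eqref{eq:Psi}. This proves the identity in \eqref{eq:cost}.

\paragraph{Bounds.} Let $F$ be $\delta_i\bar H$ or $\bar H_{\ge i}$. By \eqref{eq:YH}, $\|F\|_2\lesssim2^{-i}n$ and $\|F\|_4\lesssim n^{1/2}$. Interpolation gives
\[
\|F\|_{12/5}\lesssim2^{-2i/3}n^{5/6},\qquad\|F\|_3\lesssim2^{-i/3}n^{2/3}.
\]
With the bounds on $Y$, it follows that $\|\bar Z_{\ge i}\|_3\lesssim2^{-i/3}n^{2/3}$ and $[Z]_i\lesssim2^{-i/2}n$. Every conditional expectation of $\bar Z$ is $O(n^{1/2})$ in $\|\cdot\|_4$. We apply H\"older's inequality, placing the factors $A^k$ in high $L^p$ norms by \eqref{eq:A}, and use Lemma~\ref{lem:kernel}(A),(C). The seven terms of \eqref{eq:Psi} are then bounded, up to constants, as follows.
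\[
\begin{array}{ll}
\text{first:}&2^i\cdot2^{-2i/3}n^{5/6}\cdot2^{-i/2}n^{5/6}\\[2pt]
\text{second:}&2^{i/2}\big(n\cdot2^{-2i/3}n^{5/6}+n^{1/2}\cdot2^{-2i/3}n^{4/3}\big)\\[2pt]
\text{third:}&2^{i/2}\cdot2^{-i}n\cdot2^{-i}\cdot2^i\\[2pt]
\text{fourth and fifth:}&2^{-i/2}n\cdot n^{1/2}\cdot2^{-i}\cdot2^i\\[2pt]
\text{sixth:}&2^{i/2}\cdot(1+i)2^{-i}n\\[2pt]
\text{seventh:}&n^{1/2}\cdot(1+i)2^{-i/2}n
\end{array}
\]
Each of these is $O(2^{-i/6}n^{11/6})$. \qed

\section{Proof of Lemma~\ref{lem:twist}}\label{app:twist}
Let $O_s$ be multiplication by $e^{s\alpha Q}$. For real $s$, the process $B^s=\int O_s\,\rd B$ is a cylindrical Wiener process for the same filtration. A superscript $s$ denotes the objects built from it. Put $\ell_t^s=J_t^{-1}O_sJ_t\ell_t$, so that $\cJ\ell^s=O_s\cJ\ell$. We show below that $\|\ell^s\|<\infty$. Corollary~\ref{cor:uniform} and Lemma~\ref{lem:resolvent} then give an admissible control $u^s$ with this $\ell^s$, and $u^0=u$. Define
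\[
\phi^s=X^s+Z^s,\qquad\Phi(s)=\cE(u^s)-\fc=\tfrac12\|\ell^s\|^2+\la P_4(\bar Z^s),1\ra+\sum_i\Psi_i^s .
\]
We will show that $\Phi$ extends to a bounded holomorphic function on the disc $|s|<\eta/\fa$, for a small constant $\eta>0$. The estimate uses the conjugation idea of Combes and Thomas \cite{CT73}.

\paragraph{Conjugation.} For complex $s$ we use the same formulas and extend all scalar products bilinearly. The martingale property of the Wick polynomials persists by analytic continuation. For a tensor field $f^s$, let $\hat f$ be the result of applying $O_s^{-1}$ to each of its indices. For an operator $L$, let $\hat L=O_s^{-1}LO_s$.

The matrices $e^{s\alpha(x)Q}$ preserve the bilinear scalar product and the polynomial $P$. Hence $\hat A_t^k$ is the Wick ordered polynomial $D^kP$ of the field $O_s^{-1}\bar X_t^s$. Also, $\Phi(s)$ is given by \eqref{eq:Psi} and \eqref{eq:cost} with hats on all fields and operators, and
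\[
\hat Z=(1+\hat\cT)^{-1}(\cJ\ell-\hat Y),\qquad\hat H=\cJ\ell-\hat\cT\hat Z .
\]
The term $\cJ\ell$ here is the original one. Conjugation multiplies a kernel acting on $k$-tensors by $U^{\otimes k}$, where $U(x,x')=e^{s(\alpha(x')-\alpha(x))Q}$. For small $\eta$ and $k\le3$,
\begin{equation}\label{eq:U}
|U^{\otimes k}|\le e^{d/50},\qquad|U^{\otimes k}-1|\le d\,e^{d/50}.
\end{equation}

\paragraph{Uniform bounds.} We check, uniformly on the disc, each input of Lemma~\ref{lem:resolvent} and of the last paragraph of Appendix~\ref{app:cost}.
\begin{enumerate}
\item By \eqref{eq:U}, \eqref{eq:kernels} and \eqref{eq:majorant}, the $L^p$ bounds for $K$, $K^*$, $\cI\delta_j$ and $\Gamma_i^{(2)}$ hold for their conjugates.

\item The field $O_s^{-1}\bar X_t^s$ is a complex Gaussian field. Its second absolute moment at $x$ is at most
\[
C\int_0^t\!\!\int_M(KJ_r)(x,x')^2e^{d/25}\,\rd x'\,\rd r\lesssim2^t .
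\]
So \eqref{eq:A} holds for $\hat A_t^k$.

\item We have $O_s^{-1}\Delta O_s=\Delta+\mathcal B$, with
\[
\mathcal B=2sQ\,\nabla\alpha\cdot\nabla+sQ\,\Delta\alpha+s^2Q^2|\nabla\alpha|^2 .
\]
For small $\eta$, the operator $N_t=1-\mathcal Bg_t$ satisfies $\|N_t-1\|_{L^2\to L^2}\le\frac12$. Since $\hat J_t=J_tN_t^{-1}$, the gradient bound for $\cI$ in \eqref{eq:schauder} holds for $\hat\cI$. Also $\hat\ell_t=N_t\ell_t$, so $\|\hat\ell\|\le2\|\ell\|$.

\item On $L^2$, the operator $\hat K-K$ has norm $O(\eps)$ by \eqref{eq:U}. The operator $\hat\Gamma_i^{(3)}-\Gamma_i^{(3)}$ has norm at most $\int c_i^3\,d\,e^{d/50}\,\rd x'\lesssim1$. The norm of $\Lambda_i$ is at most $C\int c_0^3\,\rd x'\lesssim1+|\log\eps|$. So $\hat\Lambda_i\hat K-\Lambda_iK$ has norm $O(1)$, and Lemma~\ref{lem:kernel}(C) holds for $\hat\Lambda_i\hat K$.
\end{enumerate}

Items 1 and 2 give \eqref{eq:T} for $\hat\cT$. The proof of Lemma~\ref{lem:resolvent} and Corollary~\ref{cor:uniform} then give $\|\hat Z\|_4\lesssim1$. The recursion in that proof has holomorphic terms and converges uniformly, so $\hat Z$ is holomorphic in $s$. Items 1--3 give \eqref{eq:YH} for $\hat Y$ and $\hat H$, with $\|\ell\|+\|\bar Z\|_4$ replaced by a constant. With item 4, the bounds of Appendix~\ref{app:cost} yield $|\Psi_i^s|\lesssim2^{-i/6}$. Hence $\Phi$ is holomorphic and $|\Phi|\lesssim1$ on the disc.

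\paragraph{Conclusion.} On the real axis $\Phi$ has a minimum at $s=0$, because $u$ is optimal. So $\Phi'(0)=0$, and Cauchy's estimate gives $\Phi(s)-\Phi(0)\lesssim\fa^2s^2$ for real $|s|\le\eta/2\fa$. The entropy bound now follows from \eqref{eq:entropy}.

Finally, $\phi^s=O_s(\phi+\zeta^s)$ with
\[
\zeta^s=\int_0^\infty(\hat J_t-J_t)\,\rd B_t+\hat Z-Z .
\]
By \eqref{eq:U} and \eqref{eq:kernels}, the second moment of the stochastic integral at a point is at most
\[
C\int_0^\infty\!\!\int_MJ_t(x,x')^2\,d^2e^{d/25}\,\rd x'\,\rd t\lesssim\int_0^\infty2^{-t}\,\rd t .
\]
Thus $\zeta^s$ is holomorphic and $O(1)$ in $\|\cdot\|_2$ on the disc, and $\zeta^0=0$. Cauchy's estimate bounds its derivative $\zeta'$ at $s=0$ by $C\fa$. \qed

\end{document}
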